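\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Odd}{\mathbb{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\id}{\mathsf{id}}
\newcommand{\inc}{\mathsf{inc}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\zero}{\mathsf{zero}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title[Orbit problems in integer matrix groups]{Orbit problems in three-dimensional \\ integer matrix groups}
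\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20F10 (primary), 20H05, 20E45, 03D35}
\keywords{Orbit problem; conjugacy problem; matrix groups; counter machines.}

\begin{abstract}
We consider the orbit problem, and some of its relatives, for finitely generated groups of integer matrices. We construct a finitely generated free subgroup of $\SL_3(\Z)$ with a non-recursive orbit on $\Z^3$. It follows that some $\Z^3$-by-free group has undecidable conjugacy problem, and that the coset intersection problem is undecidable in $\SL_3(\Z)$. This settles all three parts of a question of Bogopolski, Martino \& Ventura (2010). The same subgroup shows that the stabilizer problem and the upper-right-corner problem are undecidable in dimension three, which improves on the dimensions four and five obtained by Carvalho (2026). Each of these matrix problems is thus decidable in $\GL_d(\Z)$ exactly when $d \leq 2$.
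\end{abstract}

\maketitle

\section{Introduction}

\noindent A basic question about a group of matrices is whether it carries one given vector to another. This is the \emph{orbit problem}. Dixon \cite{Dixon} studied it for finitely generated linear groups, alongside the problem of finding the stabilizer of a vector. For subgroups of $\GL_d(\Z)$ it is decidable in several important cases, including cyclic groups \cite{KannanLipton}, polycyclic groups \cite{EickOstheimer} and arithmetic groups \cite{GrunewaldSegal}. A survey may be found in \cite{DetinkoFlannery}.

Much of the interest in the orbit problem comes from Dehn's conjugacy problem. Bogopolski, Martino \& Ventura \cite{BMV} proved that a semidirect product $\Z^d \rtimes F_r$, with $F_r$ free of finite rank, has decidable conjugacy problem if and only if the image of $F_r$ in $\GL_d(\Z)$ has decidable orbit problem. They showed that this always holds for $d=2$, and that it can fail for every $d \geq 4$. On the remaining dimension they asked the following \cite[Question~8]{BMV}. Does every finitely generated subgroup of $\GL_3(\Z)$ have decidable orbit problem? Is there a $\Z^3$-by-free group with undecidable conjugacy problem? Is the coset intersection problem decidable in $\GL_3(\Z)$?

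Later work has strengthened the negative results, but to our knowledge always in dimension at least four. \v{S}uni\'c \& Ventura \cite{SunicVentura} found \emph{free} subgroups of $\GL_d(\Z)$ with undecidable orbit problem for $d \geq 6$. Breuillard \& Kocharyan \cite{BK} showed that in dimension nine one cannot decide whether a vector has non-trivial stabilizer, nor whether a group of rational matrices contains a non-identity element with a zero in its upper right corner. Carvalho \cite[Theorem~D]{Carvalho} recently proved the first of these problems undecidable in $\SL_4(\Z)$, and the second in $\SL_5(\Z)$, as an application of his solution of the Post correspondence problem for free groups. All of these arguments go through the direct product $F_2 \times F_2$, in the tradition of Mikhailova \cite{Mikhailova}. That group does not embed in $\SL_3(\Z)$. Nor does the direct product of two free monoids of rank two, a fact which Ko, Niskanen \& Potapov \cite{KNP} put forward as evidence for decidability in dimension three.

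We shall prove that all of the above problems are nevertheless undecidable in $\SL_3(\Z)$. Gray \& Nyberg-Brodda \cite{GNB} met the same obstruction in the braid group on four strands. They overcame it by using, in place of $F_2 \times F_2$, the right-angled Artin group
\[
A(P_4) = \langle x_1,x_2,x_3,x_4 \mid [x_1,x_2]=[x_2,x_3]=[x_3,x_4]=1 \rangle,
\]
and they proposed this substitution as a general method. The group $A(P_4)$ simulates counter machines, as Lohrey \& Steinberg \cite{LS} showed by building on \cite{AH}. The mechanism may be pictured as a family of planes glued along lines. An integer is stored as a point on a line. Inside the plane $\langle x_2,x_3\rangle$, the cyclic group $\langle x_2^{-\lambda}x_3 \rangle$ carries the point $x_2^{\lambda t}$ of one line to the point $x_3^t$ of another. The generators $x_1$ and $x_4$ then pass the integer across a line into a new plane. Kazachkov \cite[Theorem~1.4]{Kazachkov} has recently used this picture to find two finitely generated subgroups of $A(P_4)$ whose product has undecidable membership problem.

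The group $A(P_4)$ does not embed in $\SL_3(\Z)$ either (Remark~\ref{rem:noembedding}). Our construction has a similar pattern of planes and lines, in the module $\Z^3$ on which $\SL_3(\Z)$ acts. We regard $\Z^3$ as the set of polynomials of degree at most two, and the planes consist of the polynomials with a given leading coefficient. The role of $x_2^{-\lambda}x_3$ is played by the shift $f(z) \mapsto f(z+1)$. To control the states of the machine we adapt the encoding of an automaton used in \cite[Lemma~3.4]{GNB} and \cite[Lemma~11]{LS}, in which the label of a transition is placed between two markers recording its endpoints. There the markers come from a free factor, whereas ours are powers of the shift. A ping-pong argument shows that a vector which departs from the computation never returns to it.

In summary, we prove the following.
\begin{itemize}
\item The orbits and periodic points of any injective partial computable function can be read off from the action of a finitely generated free subgroup of $\SL_3(\Z)$ on $\Z^3$ (Theorem~\ref{thm:simulation}).
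\item One fixed free subgroup of $\SL_3(\Z)$ has a non-recursive orbit, and also witnesses the undecidability of the stabilizer, hyperplane, upper-right-corner, coset intersection and subgroup intersection problems (Theorem~\ref{thm:main}).
\item There is a group $\Z^3 \rtimes F_r$ with a non-recursive conjugacy class (Corollary~\ref{cor:conjugacy}).
\item Each of the six matrix problems is decidable in $\GL_d(\Z)$ if and only if $d \leq 2$ (Theorem~\ref{thm:classification}).
\end{itemize}

\section{Background}

\subsection{Orbit and intersection problems}\label{subsec:problems}

We write $\N = \{0,1,2,\dots\}$. Matrices act on column vectors from the left, and subgroups are given by finite generating sets. For subgroups $H, K \leq \GL_d(\Z)$, vectors $u,v \in \Z^d$, a matrix $P \in \GL_d(\Z)$ and a linear hyperplane $\Pi \subseteq \Q^d$, we consider the following six problems:
\begin{itemize}
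\item the \emph{orbit problem} asks whether $v \in Hu$;
\item the \emph{stabilizer problem} asks whether $\Stab_H(v) \neq 1$;
\item the \emph{hyperplane problem} asks whether $Hv \cap \Pi \neq \varnothing$;
\item the \emph{upper-right-corner problem} asks whether some non-identity element of $H$ has $(1,d)$ entry zero;
\item the \emph{coset intersection problem} asks whether $H \cap PK \neq \varnothing$;
\item the \emph{subgroup intersection problem} asks whether $H \cap K \neq 1$.
\end{itemize}
Unless some of the data are said to be fixed, they are all part of the input.

\begin{remark}\label{rem:noembedding}
It is well known that $F_2 \times \Z$ does not embed in $\GL_3(\Z)$. Indeed, a matrix with non-solvable centralizer has two equal Jordan blocks, so in dimension three it is diagonalizable with a repeated eigenvalue. For a matrix in $\GL_3(\Z)$ this forces all eigenvalues to be rational, hence equal to $\pm 1$, and the matrix has order at most two. Both $F_2 \times F_2$ and $A(P_4)$ contain $F_2 \times \Z$.
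\end{remark}

\subsection{Counter machines}

As in \cite{Minsky, Conway}, we store the counters of a machine in the prime factorization of a single number. Let $\Odd$ be the set of odd positive integers. A \emph{counter} is an odd prime $p$, and its \emph{content} at $m \in \Odd$ is the exponent of $p$ in $m$. An \emph{operation} is one of the following partial injections of $\Odd$:
\begin{itemize}
\item the identity map $\id$;
\item the map $\inc_p \colon \Odd \to p\Odd$ given by $m \mapsto pm$, or its inverse $\dec_p$;
\item the identity map $\zero_p$ of $\Odd \setminus p\Odd$.
\end{itemize}

A \emph{machine} is a finite directed graph, whose vertices are called \emph{states}, and whose edges are called \emph{transitions} and are labelled by operations. Its \emph{configuration graph} has a vertex $(s,m)$ for every state $s$ and every $m \in \Odd$. It has an edge from $(s,m)$ to $(s',\sigma(m))$ for every transition $s \xrightarrow{\sigma} s'$ and every $m$ in the domain of $\sigma$. The machine is \emph{deterministic} if the transitions leaving any given state have pairwise disjoint domains. It is \emph{reversible} if, in addition, the transitions entering any given state have pairwise disjoint ranges. In that case every component of the configuration graph is a directed cycle or a (possibly infinite) directed path.

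A \emph{program} is a deterministic machine with two distinguished states: an \emph{entry}, which no transition enters, and a different state, the \emph{exit}, which no transition leaves. It computes the partial function of $\Odd$ sending $m$ to $m'$ whenever there is a directed path from $(\text{entry},m)$ to $(\text{exit},m')$. Two reversible programs may be run in succession by identifying the exit of the first with the entry of the second. A reversible program may be run backwards by reversing its transitions and inverting their labels. Both constructions give reversible programs, which compute the composite function and the inverse function respectively.

\begin{theorem}[Minsky {\cite[Chapter~11]{Minsky}}]\label{thm:Minsky}
For every partial computable function $\psi$ from $\N$ to $\N$ there is a program which, on input $3^n$, reaches its exit if and only if $\psi(n)$ is defined, and which then has $\psi(n)$ as the content of the counter $3$.
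\end{theorem}

We need a reversible form of this theorem. The method is due to Bennett \cite{Bennett}, and was developed for counter machines by Morita \cite{Morita}. We include a proof of the exact statement that we use.

\begin{lemma}\label{lem:reversible}
Let $\psi$ be an injective partial computable function from $\N$ to $\N$. Then some reversible program computes a partial injection $\Psi$ such that
\[
\Psi(3^n) = 3^{\psi(n)} \quad \text{and} \quad \Psi^{-1}(3^n) = 3^{\psi^{-1}(n)}
\]
for all $n \in \N$, where in each equation one side is defined exactly when the other is.
\end{lemma}

\begin{proof}
Let $p,p',p''$ be distinct counters, and let $\sigma \in \{\id, \inc_{p''}\}$. Consider the program consisting of the path
\[
\text{entry} \xrightarrow{\zero_{p'}} s \xrightarrow{\zero_p} \text{exit}
\]
and a circuit of length three at $s$ labelled $\dec_p, \sigma, \inc_{p'}$ in this order. It is reversible. If $p'$ is initially empty, it moves the content of $p$ into $p'$, and when $\sigma = \inc_{p''}$ it also adds that content to $p''$. Composing such programs, with the help of a spare empty counter, we obtain reversible programs which add one counter to another or exchange two counters, and which leave the spare counter empty.

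Next we make the program of Theorem~\ref{thm:Minsky} reversible by recording its history. Take two new counters $r,r'$. Suppose that a state $s$ is entered by transitions $e_0, \dots, e_{k-1}$, where $k \geq 2$. Add new states and transitions
\[
s_0 \xrightarrow{\dec_{r'}} s_k \xrightarrow{\inc_r} s_{k-1} \xrightarrow{\inc_r} \cdots \xrightarrow{\inc_r} s_0, \qquad s_0 \xrightarrow{\zero_{r'}} s .
\]
Redirect each $e_i$ to the entry of its own copy of the program moving $r$ into $r'$, and join the exit of this copy to $s_i$ by a transition labelled $\zero_r$. If $r$ has content $y$ and $r'$ is empty when $e_i$ is used, then the new machine arrives at $s$ with $ky+i$ in $r$, with $r'$ empty, and with no other change. Do this at every such state $s$. The resulting program is reversible, since $\zero_r$ and $\inc_r$ have disjoint ranges, and $\zero_{r'}$ and $\dec_{r'}$ have disjoint domains. It still has the property stated in Theorem~\ref{thm:Minsky}.

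The function $\psi^{-1}$ is also partial computable. Let $\mathcal{P}_{+}$ and $\mathcal{P}_{-}$ be the reversible programs just obtained for $\psi$ and $\psi^{-1}$, and let $\ell \neq 3$ be a counter used by neither. Let $\mathcal{Q}_{\pm}$ run $\mathcal{P}_{\pm}$, add the counter $3$ to the counter $\ell$ using a new spare counter, and then run $\mathcal{P}_{\pm}$ backwards. This program sends $3^n$ to $3^n \ell^{\psi^{\pm 1}(n)}$, and gives no output if $\psi^{\pm 1}(n)$ is undefined.

The required program runs $\mathcal{Q}_+$, exchanges the counters $3$ and $\ell$, and runs $\mathcal{Q}_-$ backwards. If $\psi(n) = n'$, then its effect is
\[
3^n \mapsto 3^n\ell^{n'} \mapsto 3^{n'}\ell^n \mapsto 3^{n'}.
\]
It begins with $\mathcal{Q}_+$, so $\Psi(3^n)$ is undefined whenever $\psi(n)$ is. Its reverse begins with $\mathcal{Q}_-$, so $\Psi^{-1}(3^n)$ is undefined whenever $\psi^{-1}(n)$ is.
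\end{proof}

\subsection{Quadratic polynomials}

We identify $(a,b,c) \in \Z^3$ with the polynomial $f = az^2+bz+c$. We write $a(f), b(f), c(f)$ for its coefficients, and put $\|f\| = |a|+|b|+|c|$. The \emph{shift} is the matrix $T \in \SL_3(\Z)$ defined by $(Tf)(z) = f(z+1)$, so that
\begin{equation}\label{eq:shift}
T^k(a,b,c) = (a,\; b+2ak,\; c+bk+ak^2) \qquad (k \in \Z).
\end{equation}
If $f$ has degree two, then $\tau(f) = -b(f)/a(f)$ denotes the sum of its roots. Note that $\tau(T^kf) = \tau(f)-2k$.

\section{Counter machines and free subgroups of $\SL_3(\Z)$}

Let $\psi$ be a partial injection of $\N$. For $n \in \N$, we write $O(n)$ for the set of all values $\psi^k(n)$, with $k \in \Z$, that are defined. We call $n$ \emph{periodic} if $\psi^k(n) = n$ for some $k \geq 1$. All of our undecidability results will be deduced from the following theorem, whose proof occupies this section.

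\begin{theorem}\label{thm:simulation}
Let $\psi$ be an injective partial computable function from $\N$ to $\N$. Then there are a finitely generated free subgroup $H \leq \SL_3(\Z)$ and an integer $N \geq 1$ such that the vectors and planes
\[
v_n = (1,\, -3^nN-1,\, 1), \qquad \Pi_n = \{ (a,b,c) \in \Q^3 : (3^nN+1)a+b = 0 \}
\]
have the following properties for all $n,n' \in \N$:
\begin{enumerate}
\item[(i)] $v_{n'} \in Hv_n$ if and only if $n' \in O(n)$;
\item[(ii)] $\Stab_H(v_n) \neq 1$ if and only if $n$ is periodic;
\item[(iii)] $Hv_n \cap \Pi_0 \neq \varnothing$ if and only if $0 \in O(n)$;
\item[(iv)] if $O(n) = \{n\}$, then $Hv_n \cap \Pi_n = \{v_n\}$.
\end{enumerate}
\end{theorem}

\subsection{Passing an integer from line to line}

For integers $\lambda \geq 1$ and $t$, define
\[
u_\lambda = \lambda z^2 - z + 1, \qquad f_{\lambda,t} = \lambda z(z-t) - z + 1 .
\]
The construction rests on the two identities
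\begin{equation}\label{eq:key}
f_{\lambda,t} = u_\lambda + \lambda t \cdot (-z), \qquad T^t f_{\lambda,t} = u_\lambda + t \cdot (\lambda z-1).
\end{equation}
They say that, inside the affine plane $a = \lambda$, the group $\langle T \rangle$ carries the point with coordinate $\lambda t$ on one line to the point with coordinate $t$ on another. This is what $\langle x_2^{-\lambda}x_3 \rangle$ does in $A(P_4)$.

We next find matrices which glue such lines together. A \emph{frame} is a pair $(u,w)$ which is part of a basis of $\Z^3$ and satisfies $\deg u = 2$ and $\deg w = 1$. The pairs
\[
(u_\lambda, -z) \quad \text{and} \quad (u_\lambda, \lambda z - 1)
\]
occurring in \eqref{eq:key} are frames. The first is completed to a basis by $z^2$. The second is completed by $z^2+z$, because $\lambda(z^2+z) - u_\lambda - (\lambda z-1) = z$, and from $z$ one recovers $1$ and $z^2$.

Call $\gamma \in \SL_3(\Z)$ \emph{transverse} if both $\gamma$ and $\gamma^{-1}$ send the constant polynomial $1$ to a polynomial of degree two.

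\begin{lemma}\label{lem:gates}
For any two frames $(u,w)$ and $(u',w')$, possibly equal, there is a transverse matrix $\gamma \in \SL_3(\Z)$ with $\gamma u = u'$ and $\gamma w = w'$.
\end{lemma}

\begin{proof}
Extend the frames to bases $(u,w,e)$ and $(u',w',e')$ with the same orientation. For $i \in \Z$, let $\gamma_i \in \SL_3(\Z)$ send $(u,w,e)$ to $(u',w',e'+iu')$. In view of their degrees, $u$ and $w$ do not have $1$ in their span, so the $e$-coordinate $\delta$ of $1$ is non-zero. Hence
\[
a(\gamma_i 1) = a(\gamma_0 1) + i\,\delta\, a(u')
\]
vanishes for at most one $i$. Since $\gamma_i^{-1}$ sends $(u',w',e')$ to $(u,w,e-iu)$, the same is true of $a(\gamma_i^{-1}1)$. Any other value of $i$ gives a transverse matrix.
\end{proof}

The ping-pong argument requires three estimates.

\begin{lemma}\label{lem:estimates}
Let $B \geq 1$ be an integer, let $R = 20B$, and put
\begin{align*}
\cC &= \{ f \in \Z^3 : |c(f)| > 2B\,(|a(f)|+|b(f)|) \}, \\
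\cD &= \{ f \in \Z^3 : \|f\| < 4B\,|a(f)| \}.
\end{align*}
\begin{enumerate}
\item[(i)] If $\gamma$ is transverse and $\|\gamma f\| \leq B\|f\|$ for all $f$, then $\gamma\cC \subseteq \cD$.
\item[(ii)] If $|k| \geq R$, then $T^k\cD \subseteq \cC$.
\item[(iii)] If $|k| \geq R$ and $|k-t| \geq R$, then $T^k f_{\lambda,t} \in \cC$ for every $\lambda \geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $f = (a,b,c) \in \cC$. As $a(\gamma 1)$ is a non-zero integer, we have
\[
|a(\gamma f)| \geq |c| - B(|a|+|b|) > |c|/2 .
\]
Therefore $\|\gamma f\| \leq B\|f\| < 2B|c| < 4B\,|a(\gamma f)|$.

(ii) Let $f = (a,b,c) \in \cD$ and $T^kf = (a,b',c')$. By \eqref{eq:shift},
\[
|c'| \geq |a|k^2 - (|b|+|c|)|k| > |a||k|(|k|-4B) \geq 16B|a||k| ,
\]
whereas $|a|+|b'| < 4B|a| + 2|a||k| \leq 3|a||k|$.

(iii) Put $\kappa = |k|$ and $\kappa' = |k-t|$. The coefficients of $T^kf_{\lambda,t}$ are
\begin{equation}\label{eq:coefficients}
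a = \lambda, \qquad b = \lambda(2k-t)-1, \qquad c = \lambda k(k-t)-k+1 .
\end{equation}
Since $\kappa, \kappa' \geq R \geq 20$, we have $|c| \geq \lambda\kappa\kappa' - \kappa - 1 \geq \lambda\kappa\kappa'/2$, and
\[
|a|+|b| \leq \lambda(\kappa+\kappa'+2) \leq 3\lambda\max(\kappa,\kappa') \leq 3\lambda\kappa\kappa'/R .
\]
Thus $2B(|a|+|b|) \leq \tfrac{3}{10}\lambda\kappa\kappa' < |c|$.
\end{proof}

\subsection{The subgroup associated with a machine}

For the rest of this section we fix $\psi$ as in Theorem~\ref{thm:simulation}. Take the program of Lemma~\ref{lem:reversible}, and add a transition $e_*$, labelled $\id$, from its exit to its entry $s_*$. The resulting machine is reversible. Let $\Lambda$ be its configuration graph. Along a directed path in $\Lambda$, consecutive visits to the state $s_*$ are related by $\Psi$. Lemma~\ref{lem:reversible} therefore gives the following description of the component of $(s_*,3^n)$.
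\begin{itemize}
\item[($*$)] It contains $(s_*,m)$ if and only if $m = 3^{n'}$ for some $n' \in O(n)$, and it is a cycle if and only if $n$ is periodic.
\end{itemize}

Every transition has two \emph{ends}, one lying at its initial state and one at its terminal state. Let $Q$ be the set of all ends, and let $\bar q$ denote the end opposite to $q$. We identify $Q$ with $\{0,1,\dots,|Q|-1\}$ in such a way that $0$ is the terminal end of $e_*$.

Let $q$ be an end of a transition labelled $\sigma$. We write $I_q \subseteq \Odd$ for the domain of $\sigma$ if $q$ is the initial end, and for the range of $\sigma$ if $q$ is the terminal end. We put $\lambda_q = p$ if $q$ is the initial end and $\sigma = \inc_p$, or if $q$ is the terminal end and $\sigma = \dec_p$. In all other cases we put $\lambda_q = 1$. Then the transition matches $m \in I_q$ with $m' \in I_{\bar q}$ precisely when $\lambda_q m = \lambda_{\bar q}m'$. Let $L$ be twice the product of the counters used by the machine. Thus $6$ divides $L$, and whether $m \in \Odd$ belongs to $I_q$ depends only on $m$ modulo $L$.

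The pairs $(q,m)$ with $m \in I_q$ are the half-edges of $\Lambda$. We make them the vertices of an undirected graph $\Gamma$ with two types of edges:
\begin{itemize}
\item an edge of \emph{type $0$} joins $(q,m)$ to $(\bar q,m')$ if $\lambda_qm = \lambda_{\bar q}m'$;
\item an edge of \emph{type $1$} joins $(q,m)$ to $(q',m)$ if $q$ and $q'$ are distinct ends lying at the same state.
\end{itemize}
The first type joins the two halves of an edge of $\Lambda$, and the second joins two half-edges at one vertex of $\Lambda$. By reversibility, each vertex of $\Gamma$ lies on at most one edge of each type. The components of $\Gamma$ correspond to those components of $\Lambda$ that contain an edge, with cycles corresponding to cycles and paths to paths.

We now describe $\Gamma$ by a finite amount of data. A pair $\omega = (q,j) \in Q \times \{0,\dots,L-1\}$ is a \emph{port}, with \emph{partner} $\omega^*$, in either of the following cases:
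\begin{itemize}
\item $j = 0$, in which case $\omega^* = (\bar q,0)$;
\item $j \in I_q \cap I_{q'}$ for some end $q' \neq q$ lying at the same state as $q$, in which case $\omega^* = (q',j)$.
\end{itemize}
The end $q'$ is unique by reversibility, and $\omega \mapsto \omega^*$ is an involution without fixed points. For a vertex $\xi = (q,m)$ of $\Gamma$, put
\[
\omega_0(\xi) = (q,0), \qquad \omega_1(\xi) = (q,\, m \bmod L).
\]
Here $m \bmod L$ is odd, and in particular non-zero. For $\epsilon \in \{0,1\}$, the vertex $\xi$ lies on an edge of type $\epsilon$ if and only if $\omega_\epsilon(\xi)$ is a port. In that case the other endpoint $\xi'$ satisfies $\omega_\epsilon(\xi') = \omega_\epsilon(\xi)^*$.

Give the port $(q,j)$ the frame $(u_{\lambda_q}, -z)$ if $j=0$, and the frame $(u_{\lambda_q}, \lambda_q z - 1)$ otherwise. By Lemma~\ref{lem:gates}, we may choose transverse matrices $\gamma_\omega$ such that $\gamma_\omega$ takes the frame of $\omega$ to the frame of $\omega^*$, and $\gamma_{\omega^*} = \gamma_\omega^{-1}$. Having chosen these finitely many matrices, we fix an integer $B \geq 1$ with $\|\gamma_\omega f\| \leq B\|f\|$ for all $\omega$ and $f$. Let $R$, $\cC$ and $\cD$ be as in Lemma~\ref{lem:estimates}, and put
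\[
N = R(|Q|+1), \qquad M = NL, \qquad \rho(q,j) = Rq+Nj .
\]
The map $\rho$ sends $Q \times \{0,\dots,L-1\}$ injectively into the set of multiples of $R$ in the interval $[0,M)$. Note also that $|Q|+1$ is odd.

We define $H \leq \SL_3(\Z)$ to be the group generated by $T^M$ and the matrices
\[
h_\omega = T^{-\rho(\omega^*)}\, \gamma_\omega\, T^{\rho(\omega)},
\]
where $\omega$ ranges over the ports. These are our analogues of the encoded transitions in \cite[Lemma~3.4]{GNB}. Observe that $h_{\omega^*} = h_\omega^{-1}$.

To a vertex $\xi = (q,m)$ of $\Gamma$ we attach a polynomial and two integers:
\[
F_\xi = T^{-Rq} f_{\lambda_q, Nm}, \qquad y_0(\xi) = Rq, \qquad y_1(\xi) = Rq+Nm .
\]
By construction,
\begin{equation}\label{eq:congruence}
y_\epsilon(\xi) \equiv \rho(\omega_\epsilon(\xi)) \pmod M .
\end{equation}
If an edge of type $\epsilon$ is traversed from $\xi$ to $\xi'$, then we give it the \emph{label}
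\begin{equation}\label{eq:label}
T^{-y_\epsilon(\xi')}\, \gamma_{\omega}\, T^{y_\epsilon(\xi)}, \qquad \text{where } \omega = \omega_\epsilon(\xi).
\end{equation}
By \eqref{eq:congruence} this label belongs to $\langle T^M \rangle h_\omega \langle T^M \rangle \subseteq H$. Traversing the edge in the opposite direction inverts the label. The label of an edge path is the product of the labels of its edges, written from right to left.

\begin{lemma}\label{lem:step}
The label of any edge path in $\Gamma$ from $\xi$ to $\xi'$ sends $F_\xi$ to $F_{\xi'}$.
\end{lemma}

\begin{proof}
It is enough to treat a single edge. For $\xi = (q,m)$, the identities \eqref{eq:key} read
\[
T^{y_0(\xi)}F_\xi = u_{\lambda_q} + N\lambda_q m \cdot (-z), \qquad T^{y_1(\xi)}F_\xi = u_{\lambda_q} + Nm \cdot (\lambda_q z - 1).
\]
The number $\lambda_qm$ is the same at both endpoints of an edge of type $0$, and the number $m$ is the same at both endpoints of an edge of type $1$. Since $\gamma_\omega$ takes the frame of $\omega$ to that of $\omega^*$, in either case it sends $T^{y_\epsilon(\xi)}F_\xi$ to $T^{y_\epsilon(\xi')}F_{\xi'}$.
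\end{proof}

\subsection{The orbits of the subgroup}

It remains to show that $H$ relates the polynomials $F_\xi$ in no other way. Let
\[
\cE = \bigcup_{k \in R\Z} T^k \cD .
\]
This set consists of polynomials of degree two, and it is invariant under $T^{\pm M}$. It will contain every polynomial that has left the computation. The sum of the roots distinguishes such polynomials from the $F_\xi$.

\begin{lemma}\label{lem:separation}
Let $\xi = (q,m)$ and $\xi' = (q',m')$ be vertices of $\Gamma$, and let $i \in \Z$.
\begin{enumerate}
\item[(i)] No $f \in \cE$ satisfies $\tau(f) = \tau(F_\xi)$. In particular, $T^{Mi}F_\xi \notin \cE$.
\item[(ii)] If $\tau(T^{Mi}F_\xi) = \tau(F_{\xi'})$, then $q = q'$ and $m - 2Li = m'$.
\item[(iii)] If $T^{Mi}F_\xi = F_{\xi'}$, then $i = 0$ and $\xi = \xi'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\tau(f_{\lambda,t}) = t + 1/\lambda$, we have
\begin{equation}\label{eq:tau}
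\tau(T^{Mi}F_\xi) = R\bigl(2q + (|Q|+1)(m-2Li)\bigr) + 1/\lambda_q .
\end{equation}

(i) The numbers $|Q|+1$ and $m$ are odd, so $\tau(F_\xi)$ lies within $1$ of an odd multiple of $R$. On the other hand $|\tau| < 4B$ on $\cD$, so for $f \in \cE$ the number $\tau(f)$ lies within $4B$ of an even multiple of $R$. As $R > 4B+1$, the two numbers differ.

(ii) Since $0 < 1/\lambda_q,\, 1/\lambda_{q'} \leq 1$, equation \eqref{eq:tau} gives
\[
2q + (|Q|+1)(m-2Li) = 2q' + (|Q|+1)m' .
\]
Reducing modulo the odd number $|Q|+1$ shows that $q = q'$, and then $m-2Li = m'$.

(iii) By (ii) we have $q = q'$, so $T^kf_{\lambda,Nm} = f_{\lambda,Nm'}$, where $k = Mi$ and $\lambda = \lambda_q$. Comparing constant terms with the help of \eqref{eq:coefficients} gives $k\,(\lambda(k-Nm)-1) = 0$. The second factor is congruent to $-1$ modulo $R$. Hence $i = 0$, and $m = m'$ by (ii).
\end{proof}

\begin{proposition}\label{prop:orbits}
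The group $H$ is free, with a basis consisting of $T^M$ and one matrix from each pair $\{h_\omega, h_{\omega^*}\}$. Moreover, for every $h \in H$ and every vertex $\xi$ of $\Gamma$, one of the following holds:
\begin{enumerate}
\item[(a)] $hF_\xi \in \cE$;
\item[(b)] $h = T^{Mi}g$, where $i \in \Z$ and $g$ is the label of an edge path starting at $\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
A reduced word in the proposed basis has the form
\begin{equation}\label{eq:word}
h = T^{Mi_r}\, h_{\eta_r}\, T^{Mi_{r-1}} \cdots T^{Mi_1}\, h_{\eta_1}\, T^{Mi_0},
\end{equation}
where $r \geq 0$, the $\eta_l$ are ports, and there is no $l$ with $0<l<r$ such that both $i_l = 0$ and $\eta_{l+1} = \eta_l^*$. Suppose that $r \geq 1$. Substituting the definition of $h_\omega$, we obtain
\[
h = T^{k_r}\, \gamma_{\eta_r}\, T^{k_{r-1}} \cdots T^{k_1}\, \gamma_{\eta_1}\, T^{k_0},
\]
where every $k_l$ is a multiple of $R$, and
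\[
k_0 = \rho(\eta_1) + Mi_0, \qquad k_l = \rho(\eta_{l+1}) - \rho(\eta_l^*) + Mi_l \quad (0<l<r).
\]
The word is reduced and $\rho$ is injective modulo $M$. Hence for $0<l<r$ we have $k_l \neq 0$, and so $|k_l| \geq R$. Applying parts (i) and (ii) of Lemma~\ref{lem:estimates} alternately, we find that
\begin{equation}\label{eq:pingpong}
T^{k_0}f \in \cC \quad \Longrightarrow \quad hf \in T^{k_r}\cD \subseteq \cE .
\end{equation}
Furthermore, part (iii) of that lemma shows that for every vertex $\xi$,
\begin{equation}\label{eq:exits}
k \in R\Z \setminus \{y_0(\xi), y_1(\xi)\} \quad \Longrightarrow \quad T^kF_\xi \in \cC .
\end{equation}

We first prove freeness. Let $r \geq 1$, take any vertex $\xi$, and choose $i$ so that $k_0+Mi$ is neither $y_0(\xi)$ nor $y_1(\xi)$. Put $f = T^{Mi}F_\xi$. Then $hf \in \cE$ by \eqref{eq:exits} and \eqref{eq:pingpong}, while $f \notin \cE$ by Lemma~\ref{lem:separation}(i). Thus $h \neq 1$. A non-empty reduced word with $r=0$ is a non-zero power of $T$, and so is also non-trivial.

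We prove the second assertion by induction on $r$, for all vertices $\xi$ at once. If $r = 0$, then (b) holds with the empty path. Let $r \geq 1$. If $k_0$ is neither $y_0(\xi)$ nor $y_1(\xi)$, then (a) holds by \eqref{eq:exits} and \eqref{eq:pingpong}.

Suppose instead that $k_0 = y_\epsilon(\xi)$. By \eqref{eq:congruence} and the injectivity of $\rho$ modulo $M$, we have $\omega_\epsilon(\xi) = \eta_1$. Thus $\omega_\epsilon(\xi)$ is a port, and an edge of type $\epsilon$ leads from $\xi$ to some vertex $\xi'$. By \eqref{eq:label}, its label has the form $g_1 = T^{Mi}h_{\eta_1}T^{Mi_0}$ for some $i \in \Z$. Hence $h' = hg_1^{-1}$ is given by a reduced word of the form \eqref{eq:word} with $r-1$ in place of $r$. Also $hF_\xi = h'F_{\xi'}$ by Lemma~\ref{lem:step}. By induction, (a) or (b) holds for $h'$ and $\xi'$, and then the same alternative holds for $h$ and $\xi$.
\end{proof}

\begin{corollary}\label{cor:transporter}
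Let $h \in H$, and let $\xi, \xi'$ be vertices of $\Gamma$. Then $hF_\xi = F_{\xi'}$ if and only if $h$ is the label of an edge path from $\xi$ to $\xi'$.
\end{corollary}

\begin{proof}
One direction is Lemma~\ref{lem:step}. Conversely, suppose that $hF_\xi = F_{\xi'}$. Lemma~\ref{lem:separation}(i) excludes case (a) of Proposition~\ref{prop:orbits}. So $h = T^{Mi}g$, where $g$ labels a path from $\xi$ to some $\xi''$. Then $T^{Mi}F_{\xi''} = F_{\xi'}$, and Lemma~\ref{lem:separation}(iii) gives $i=0$ and $\xi'' = \xi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
The group $H$ is free of finite rank by Proposition~\ref{prop:orbits}. The end $0$ lies at $s_*$, and it has $I_0 = \Odd$ and $\lambda_0 = 1$. Put $\xi_n = (0,3^n)$, so that
\[
F_{\xi_n} = z^2 - (3^nN+1)z + 1 = v_n .
\]
By ($*$), the vertices of the form $(0,m)$ in the component of $\xi_n$ are exactly the $\xi_{n'}$ with $n' \in O(n)$, and this component is a cycle if and only if $n$ is periodic. Part (i) now follows from Corollary~\ref{cor:transporter}.

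By the same corollary, $\Stab_H(v_n)$ is the set of labels of closed paths at $\xi_n$. If $n$ is not periodic, then the component of $\xi_n$ is a tree. Every closed path can then be reduced to the empty path by removing backtracks, so its label is trivial. If $n$ is periodic, consider the path going once around the cycle. Its edges alternate in type. Its label is therefore a word of the form \eqref{eq:word} with $r \geq 2$, in which the second coordinates of the ports $\eta_l$ are alternately zero and non-zero. Partners have equal second coordinates, so this word is reduced, and the label is non-trivial. This proves (ii).

For the last two parts, note that $v_{n'} \in \Pi_{n'}$ for all $n'$, and suppose that $f \in Hv_n \cap \Pi_{n'}$. By Proposition~\ref{prop:orbits}, either $f \in \cE$, or $f = T^{Mi}F_\xi$ for some $i \in \Z$ and some $\xi$ in the component of $\xi_n$. In both cases $f$ has degree two, so the condition $f \in \Pi_{n'}$ says that $\tau(f) = \tau(v_{n'})$. Lemma~\ref{lem:separation}(i) excludes the first case. In the second, Lemma~\ref{lem:separation}(ii) shows that $\xi = \xi_{n''}$ for some $n'' \in O(n)$, and that
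\[
3^{n''} - 2Li = 3^{n'} .
\]
If $n' = 0$, then $n'' = 0$ because $3$ divides $L$, and so $0 \in O(n)$. Together with (i), this proves (iii). If $n' = n$ and $O(n) = \{n\}$, then $n'' = n$ and $i = 0$, so $f = v_n$. This proves (iv).
\end{proof}

\section{Undecidability in integer matrix groups}

We now choose a function $\psi$ that has both a non-recursive orbit and a non-recursive set of periodic points. Periodicity has been used as a source of undecidability for reversible machines by Kari \& Ollinger \cite{KariOllinger}, and it also underlies the results of \cite{Carvalho}.

\begin{theorem}\label{thm:main}
There is a fixed finitely generated free subgroup $H \leq \SL_3(\Z)$ with all of the following properties.
\begin{enumerate}
\item[(i)] For a fixed vector $v_0 \in \Z^3$, the orbit $Hv_0$ is not recursive.
\item[(ii)] No algorithm decides, given $v \in \Z^3$, whether $\Stab_H(v) \neq 1$.
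\item[(iii)] For a fixed plane $\Pi_0 \subseteq \Q^3$, no algorithm decides, given $v \in \Z^3$, whether $Hv$ meets $\Pi_0$.
\item[(iv)] No algorithm decides, given $P \in \SL_3(\Z)$, whether $P^{-1}HP$ contains a non-identity matrix with $(1,3)$ entry zero.
\item[(v)] For a fixed subgroup $K \cong \Z^2 \rtimes \SL_2(\Z)$ of $\SL_3(\Z)$ and a fixed elementary matrix $E$, neither of the sets
\[
\{ k \in \N : H \cap E^kK \neq \varnothing \}, \qquad \{ k \in \N : H \cap E^kKE^{-k} \neq 1 \}
\]
is recursive.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $S \subseteq \N$ be a recursively enumerable set which contains $0$ and is not recursive. Let $n_0 = 0, n_1, n_2, \dots$ be a computable enumeration of $S$ without repetitions. Define
\[
\psi(2n_i) = 2n_{i+1}, \qquad \psi(2n_i+1) = 2n_i+1 \qquad (i \in \N),
\]
and leave $\psi$ undefined elsewhere. This is an injective partial computable function. For all $n \in \N$ we have $O(2n+1) = \{2n+1\}$, and
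\[
n \in S \iff 2n \in O(0) \iff 0 \in O(2n) \iff 2n+1 \text{ is periodic}.
\]
Apply Theorem~\ref{thm:simulation} to $\psi$. The vectors $v_n$ are computable from $n$, and each of the conditions
\[
v_{2n} \in Hv_0, \qquad \Stab_H(v_{2n+1}) \neq 1, \qquad Hv_{2n} \cap \Pi_0 \neq \varnothing
\]
is equivalent to $n \in S$. This proves (i), (ii) and (iii).

For (iv), let $P \in \SL_3(\Z)$ have columns $(0,1,0)$, $(0,0,1)$ and $v_{2n+1}$, in this order. The last two columns span $\Pi_{2n+1}$. Hence, for $h \in H$, the $(1,3)$ entry of $P^{-1}hP$ vanishes if and only if $hv_{2n+1} \in \Pi_{2n+1}$. By Theorem~\ref{thm:simulation}(iv), this happens if and only if $h$ fixes $v_{2n+1}$. A non-identity element with this property therefore exists if and only if $n \in S$.

For (v), let $K$ be the stabilizer of $v_0$ in $\SL_3(\Z)$. Since $v_0$ is primitive, $K$ is isomorphic to $\Z^2 \rtimes \SL_2(\Z)$, and in particular it is finitely generated. Define $E$ by $E(a,b,c) = (a,b-a,c)$. For $k = (3^n-1)N$ we have $E^kv_0 = v_n$. Thus $H$ meets $E^kK$ if and only if $v_n \in Hv_0$, and $H \cap E^kKE^{-k} = \Stab_H(v_n)$. The claim now follows from the equivalences above.
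\end{proof}

Parts (i) and (v) answer the first and third parts of \cite[Question~8]{BMV}. The remaining part is answered by the next result.

\begin{corollary}\label{cor:conjugacy}
There is a group of the form $\Z^3 \rtimes F_r$ with a non-recursive conjugacy class. It may be taken to be a finitely presented subgroup of $\SL_4(\Z)$. Consequently, all groups of the form $\Z^d \rtimes F_r$ have decidable conjugacy problem if and only if $d \leq 2$.
\end{corollary}

\begin{proof}
Let $G = \Z^3 \rtimes H$, with $H$ as in Theorem~\ref{thm:main}. This group is finitely presented because $H$ is free of finite rank, and it embeds in $\SL_4(\Z)$ as a group of affine transformations. The conjugacy class of $v_0$ in $G$ is the non-recursive set $Hv_0$. For $d > 3$ take $G \times \Z^{d-3}$. Decidability for $d \leq 2$ is proved in \cite{BMV}.
\end{proof}

\begin{remark}
Breuillard \& Kocharyan \cite{BK} also consider the problem of whether a finitely generated group of rational matrices contains an element with a zero in its upper \emph{left} corner. This too is undecidable in dimension three. Indeed, for $n \geq 1$ write $H$ in the basis $v_{2n}, v_0, (0,0,1)$ of $\Q^3$. The last two vectors span $\Pi_0$, so the resulting subgroup of $\SL_3(\Q)$ contains a matrix with $(1,1)$ entry zero if and only if $n \in S$.
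\end{remark}

Combining Theorem~\ref{thm:main} with standard facts about virtually free groups determines the status of the problems of \S\ref{subsec:problems} in every dimension.

\begin{theorem}\label{thm:classification}
Each of the following problems is decidable in $\GL_d(\Z)$ if and only if $d \leq 2$: the orbit problem, the stabilizer problem, the hyperplane problem, the upper-right-corner problem, the coset intersection problem, and the subgroup intersection problem. The same holds for $\SL_d(\Z)$.
\end{theorem}

\begin{proof}
For $d \geq 3$, let $\SL_3(\Z)$ act on the coordinates $1$, $2$ and $d$ of $\Z^d$, and enlarge $\Pi_0$ by the span of the other coordinate vectors. Theorem~\ref{thm:main} then shows that all six problems are undecidable in $\SL_d(\Z)$.

The case $d=1$ is trivial, and we recall the usual argument for $d = 2$. Fix a free normal subgroup $F$ of finite index in $\GL_2(\Z)$. Given $H$ and $K$, we can compute generators and coset representatives for the finite-index subgroups $H_0 = H \cap F$ and $K_0 = K \cap F$. By the theorem of Benois \cite{Benois}, the reduced words representing the elements of a coset of a finitely generated subgroup of $F$ form an effectively constructible regular language. So we can decide whether $H_0 \cap K_0 \neq 1$, and whether a given left coset of $H_0$ meets a given left coset of $K_0$. Finitely many such tests solve the two intersection problems.

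Two non-zero vectors $u,v \in \Z^2$ lie in the same $\GL_2(\Z)$-orbit exactly when their entries have the same greatest common divisor. In that case the matrices taking $u$ to $v$ form a computable coset of the stabilizer of $u$, for which we can compute a finite generating set. Thus the orbit and stabilizer problems reduce to the intersection problems. A line in $\Q^2$ contains only two integer vectors with a given non-zero greatest common divisor, so the hyperplane problem reduces to the orbit problem. Finally, the upper-right-corner problem is the subgroup intersection problem for $H$ and the group of lower triangular matrices.
\end{proof}

Our results do not settle the subgroup membership problem for $\SL_3(\Z)$, for which see \cite{Dong}. In fact, membership in the group $H$ above is decidable. To see this, let $h$ be a word of the form \eqref{eq:word} with $r \geq 1$. By \eqref{eq:exits}, we have $T^{k_0}f \in \cC$ for at least one $f \in \{v_0, T^Mv_0\}$. The inequalities in the proof of Lemma~\ref{lem:estimates} then bound $r$ and all the $|k_l|$ effectively in terms of $\|hf\|$, so only finitely many words need to be compared with a given matrix. This distinguishes $H$ from the four-dimensional examples of \cite{BMV}, whose orbit problems are undecidable because their membership problems are.

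The construction suggests two further questions. First, the rank of $H$ grows with the size of the machine. The groups $\Z^3 \rtimes \Z$ are polycyclic, and so have decidable conjugacy problem, but we do not know whether this is true of every group $\Z^3 \rtimes F_2$. Second, the unipotent matrix $T^M$ is essential to our argument. It would be interesting to know whether a finitely generated subgroup of $\SL_3(\Z)$ without non-trivial unipotent elements can have a non-recursive orbit.

\begin{thebibliography}{BMV10}

\bibitem[AH89]{AH}
I.~J. Aalbersberg and H.~J. Hoogeboom, \emph{Characterizations of the decidability of some problems for regular trace languages}, Math. Systems Theory \textbf{22} (1989), 1--19.

\bibitem[Ben69]{Benois}
M. Benois, \emph{Parties rationnelles du groupe libre}, C. R. Acad. Sci. Paris S\'er. A \textbf{269} (1969), 1188--1190.

\bibitem[Ben73]{Bennett}
C.~H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. \textbf{17} (1973), 525--532.

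\bibitem[BK24]{BK}
E. Breuillard and G. Kocharyan, \emph{Undecidability of the stabilizer and zero-in-the-corner problems for matrix groups}, \texttt{arXiv:2403.14875} (2024).

\bibitem[BMV10]{BMV}
O. Bogopolski, A. Martino, and E. Ventura, \emph{Orbit decidability and the conjugacy problem for some extensions of groups}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2003--2036. Questions are numbered as in \texttt{arXiv:0712.3104}.

\bibitem[Car26]{Carvalho}
A. Carvalho, \emph{The Post Correspondence Problem for free groups is undecidable}, \texttt{arXiv:2607.13951} (2026).

\bibitem[Con72]{Conway}
J.~H. Conway, \emph{Unpredictable iterations}, Proceedings of the Number Theory Conference (Boulder, 1972), University of Colorado, 1972, pp.~49--52.

\bibitem[DF18]{DetinkoFlannery}
A.~S. Detinko and D.~L. Flannery, \emph{Linear groups and computation}, \texttt{arXiv:1805.05984} (2018).

\bibitem[Dix85]{Dixon}
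J.~D. Dixon, \emph{The orbit-stabilizer problem for linear groups}, Canad. J. Math. \textbf{37} (1985), 238--259.

\bibitem[Don23]{Dong}
R. Dong, \emph{Recent advances in algorithmic problems for semigroups}, ACM SIGLOG News \textbf{10} (2023), no.~4, 3--23.

\bibitem[EO03]{EickOstheimer}
B. Eick and G. Ostheimer, \emph{On the orbit-stabilizer problem for integral matrix actions of polycyclic groups}, Math. Comp. \textbf{72} (2003), 1511--1529.

\bibitem[GNB24]{GNB}
R.~D. Gray and C.-F. Nyberg-Brodda, \emph{Membership problems in braid groups and Artin groups}, \texttt{arXiv:2409.11335} (2024).

\bibitem[GS80]{GrunewaldSegal}
F. Grunewald and D. Segal, \emph{Some general algorithms. I. Arithmetic groups}, Ann. of Math. (2) \textbf{112} (1980), 531--583.

\bibitem[Kaz26]{Kazachkov}
I. Kazachkov, \emph{The membership problem for right-angled Artin groups and mapping class groups}, \texttt{arXiv:2611.37215} (2026).

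\bibitem[KL86]{KannanLipton}
R. Kannan and R.~J. Lipton, \emph{Polynomial-time algorithm for the orbit problem}, J. ACM \textbf{33} (1986), 808--821.

\bibitem[KNP18]{KNP}
S.-K. Ko, R. Niskanen, and I. Potapov, \emph{On the identity problem for the special linear group and the Heisenberg group}, Proceedings of ICALP 2018; \texttt{arXiv:1706.04166}.

\bibitem[KO08]{KariOllinger}
J. Kari and N. Ollinger, \emph{Periodicity and immortality in reversible computing}, Proceedings of MFCS 2008, Lecture Notes in Comput. Sci., vol. 5162, Springer, 2008, pp.~419--430.

\bibitem[LS08]{LS}
M. Lohrey and B. Steinberg, \emph{The submonoid and rational subset membership problems for graph groups}, J. Algebra \textbf{320} (2008), 728--755.

\bibitem[Mik58]{Mikhailova}
K.~A. Mikhailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

\bibitem[Min67]{Minsky}
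M.~L. Minsky, \emph{Computation: finite and infinite machines}, Prentice-Hall, 1967.

\bibitem[Mor96]{Morita}
K. Morita, \emph{Universality of a reversible two-counter machine}, Theoret. Comput. Sci. \textbf{168} (1996), 303--320.

\bibitem[\v{S}V12]{SunicVentura}
Z. \v{S}uni\'c and E. Ventura, \emph{The conjugacy problem in automaton groups is not solvable}, J. Algebra \textbf{364} (2012), 148--154.

\end{thebibliography}

\end{document}
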